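# On Kolyvagin's theorem for special cycles on compact Shimura varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $(G,\mathcal X)$ be a Shimura datum of abelian type with reflex field $F_0$, and let $Z$ be the center of $G$. We assume throughout that $G^{\rm ad}$ is anisotropic, that $Z(\mathbb Q)$ is discrete in $Z(\mathbb A_f)$, and that $\mathcal X$ has odd dimension $d=2c-1$. The Shimura varieties $X_K$ of neat level are then smooth and projective. We write $H^j(X_K,-)$ for their étale cohomology over $\overline{\mathbb Q}$, and $\Gamma_L$ for the absolute Galois group of a field $L$.

Let $E/\mathbb Q_p$ be a finite extension with ring of integers $\mathcal O$. Let $\pi$ be an absolutely irreducible smooth $E$-representation of $G(\mathbb A_f)$ which occurs in the cohomology in degree $d$ only. We attach to it the representation of $\Gamma_{F_0}$
$$V=\mathrm{Hom}_{G(\mathbb A_f)}\big(\pi,\varinjlim_K H^d(X_K,E(c))\big).$$
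By Matsushima's formula, every rank one projector of $\pi^K$ comes from a Hecke operator $e_0$ which projects $H^*(X_K,E(c))$ onto a copy of $V$.

**Definition** Let $L\supset F_0$ be a number field, and let $z$ be a $\Gamma_L$-invariant linear combination of special subvarieties of codimension $c$ in $X_K$. Then $e_0z$ is homologically trivial, and we call its Abel–Jacobi image $e_0\mathrm{AJ}(e_0z)\in H^1(L,V)$ a *special class*. If $W$ is a representation of $\Gamma_{\mathbb Q}$, we also call special the classes in $H^1(\mathbb Q,W)$ obtained from these by a $\Gamma_L$-equivariant map $V\to W$ followed by corestriction.

On a Shimura curve, these are the classes of CM points. By the work of Kolyvagin [Ko] and Nekovář [Ne], a nonzero such class spans the corresponding Selmer group. In higher dimension, this has been proved one family of cycles at a time, under various hypotheses on $p$ and on the image of Galois. The known cases include Hirzebruch–Zagier cycles [Liu], Cornut's cycles [Co], unitary Gan–Gross–Prasad cycles [LTXZZ, LS], unitary theta cycles [Di] and Kudla's cycles on threefolds [Sw]. They suggest the following question.

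**Question 1** *Does a nonzero special class in an irreducible Galois representation always span its Bloch–Kato Selmer group?*

The method of Euler systems cannot treat Question 1 in general. It needs a tower of abelian extensions carrying new cycles, which most special subvarieties do not provide. It also needs a Galois element $\sigma$ for which $V/(\sigma-1)V$ is a line. Loeffler [Lo] and Studnia [St] showed that such an element can fail to exist for tensor products, and Studnia asks how a Selmer group could be bounded in its absence. Bipartite Euler systems, for their part, require a separate study of the special fibres of each Shimura variety.

We answer Question 1 without either kind of Euler system. To state the result, let $r$ be the minuscule representation of the dual group $\hat G$ defined by the Hodge cocharacter.

**Definition** We say that $\pi$ is *of stable type* if the following conditions hold:

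- (H) $\pi$ occurs in $\varinjlim_K H^0(X_K,\Omega^d)\otimes_{\mathbb Q}E$.
- (L) There is a continuous homomorphism $\rho_\pi:\Gamma_{\mathbb Q}\to{}^CG(E)$ to the $C$-group which is unramified and matches the Satake parameters of $\pi$ at almost all primes, as in [BG, §5.3]. Moreover, $V\simeq r\circ\rho_\pi$ on some open subgroup.
- (P) At every finite place, the Weil–Deligne representation of $V$ is pure of weight $-1$, in the sense of the weight-monodromy conjecture.

These are the standard expectations for a tempered, non-endoscopic $\pi$. They involve neither cycles nor Selmer groups.

**Theorem A** *Assume that $p\nmid|\pi_0(Z)|$, that $\pi$ is of stable type, and that the Zariski closure of the image of $\rho_\pi$ contains $\hat G^{\rm der}$. Let $W$ be an absolutely irreducible representation of $\Gamma_{\mathbb Q}$, and let $x\in H^1(\mathbb Q,W)$ be a nonzero special class. Then $W\simeq W^*(1)$ and*
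$$H^1_f(\mathbb Q,W)=E\cdot x.$$
*In particular, if $F_0$ is also the reflex field of the adjoint datum, every nonzero special class in $H^1(F_0,V)$ spans $H^1_f(F_0,V)$.*

The subgroups defining the cycles are arbitrary; they need not be spherical. Nothing is assumed about the residual representation or the level at $p$.

For particular cycles, the density assumption can be weakened. Let $F$ be a totally real field. Let $\mathsf V$ be an anisotropic quadratic space over $F$ of dimension $2m+1$, with signature $(2m-1,2)$ at one real place and positive definite at the others. Each totally positive definite subspace $\mathsf U\subset\mathsf V$ of dimension $m$ defines special subvarieties of codimension $m$, attached to $\mathrm{SO}(\mathsf U^\perp)\subset\mathrm{SO}(\mathsf V)$. We call their linear combinations *Kudla cycles*.

**Theorem B** *Let $\Pi$ be a cuspidal representation of $\mathrm{GL}_{2m}(\mathbb A_F)$ of symplectic type, with the infinitesimal character of the trivial representation. Let $\pi$ be the finite part of an automorphic representation of $\mathrm{SO}(\mathsf V)$ with parameter $\Pi$. Let $p$ be any prime, and let $\rho_\Pi\simeq\rho_\Pi^*(1)$ be the $p$-adic representation attached to $\Pi$. Assume that $\rho_\Pi$ is absolutely irreducible on every open subgroup of $\Gamma_F$.*

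*Then $V\simeq\rho_\Pi$. If some Kudla cycle defined over $F$ has a nonzero class in $H^1(F,V)$, then*
$$\dim H^1_f(F,\rho_\Pi)=1.$$

**Remarks**

(i) By Theorem A, all special classes in $H^1(\mathbb Q,W)$ are proportional, even if they come from different subgroups. They all vanish as soon as the Selmer group has dimension at least two.

(ii) Both theorems rely on the description of the cohomology of Shimura varieties by Daniels, van Hoften, Kim and Zhang [DHKZ]. Theorem B also uses Arthur's multiplicity formula [Is], whose proof assumes the twisted weighted fundamental lemma. That formula serves only to find the degrees and Hodge types in which $\pi$ occurs.

(iii) The proof runs as follows. The class $x$ defines an affine action of $\Gamma_{\mathbb Q}$ on $W$, whose adjoint representation $M$ is an extension of $\mathrm{Lie}\,\hat G^{\rm der}$ by $W$. We show that every special cycle is a norm from Taylor–Wiles level, up to a Hecke operator of fixed shape. The affine action therefore deforms in every Taylor–Wiles direction. The resulting ramified classes bound $H^1_f(M^*(1))$, and global duality then bounds $H^1_f(W)$.

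(iv) Several ideas are borrowed. Bounding adjoint Selmer groups in this way goes back to Flach and Taylor–Wiles. Our use of ultrafilters at a point of characteristic zero follows Pan and Newton–Thorne [NT]; see also [KP]. The degeneration of the Iwahori–Hecke algebra is used as in [Ve], and the weights of torsion cohomology as in [EG]. The closest Galois-theoretic precedent is the use of tame *abelian* twists, Frobenius evaluations and commutators by OpenAI (see [BT]), Fan–Wan and Xu [Xu]. Here the abelian twists are replaced by deformations of $\rho_\pi$ itself.

We do not treat non-compact Shimura varieties or non-constant coefficients, and we do not address the rank zero question of [St]. Theorem B also leaves open its converse: if the Selmer group is a line, must some Kudla cycle, for a suitable $\mathsf V$, have a nonzero class?

## 1. The cohomology at an auxiliary split prime

We assume from now on that $p\nmid|\pi_0(Z)|$ and that $\pi$ is of stable type. In this section we collect properties of the cohomology which are uniform in an auxiliary level.

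**Notation** Write $X=X_K$. Let $L\supset F_0$ be a Galois number field splitting $G$. Let $S\ni p$ be a finite set of primes outside which $K$ is hyperspecial and all our data are unramified, and suppose that $K_S$ is neat. We may shrink $K$ and enlarge $L,S,E$ finitely many times, since this only multiplies special classes by nonzero constants.

Let $B=TN$ be a Borel subgroup of $G$ over $L$, with Weyl group $\mathcal W$, and put $X_*=X_*(T)=X^*(\hat T)$. Let $\omega$ be the cyclotomic character, of Hodge–Tate weight $-1$. We assume that $\omega(\Gamma_L)\subset1+4p\mathbb Z_p$, so that the binomial series defines $\omega^{1/2}$ on $\Gamma_L$.

A *split place* is a place $w$ of $L$ above a totally split prime $\ell\notin S$. It identifies $L_w$ with $\mathbb Q_\ell$, and we put $\ell^{1/2}=\omega^{1/2}(\mathrm{Frob}_w)$, using the arithmetic Frobenius.

For $L$ large, condition (L) gives a homomorphism $\rho:\Gamma_L\to\hat G(E)$ such that $\rho(\mathrm{Frob}_w)$ is the Satake parameter of $\pi$ at $w$ and $V\simeq\omega^{1/2}\otimes r\circ\rho$. Write
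$$\mathbf V=\mathrm{Ind}_L^{\mathbb Q}V=\bigoplus_{\gamma\in\mathrm{Gal}(L/\mathbb Q)}V_\gamma,$$
and use the same subscript for other induced modules. Then $\Gamma_L$ acts on $V_\gamma$ by $\omega^{1/2}\otimes r_\gamma\circ\rho$, where $r_\gamma=r\circ\mathrm{Ad}\,\rho_\pi(\gamma)^{-1}$ for a lift of $\gamma$.

Let $w$ be a split place. Let $I\subset K_\ell$ be the Iwahori subgroup, $I^+$ its pro-$\ell$ radical, $I_1=Z(\mathbb Z_\ell)I^+$ and $\Delta=I/I_1$. The levels $I_1$ and $I$ define covers
$$X_1(w)\xrightarrow{\ \mathrm{pr}_1\ }X_0(w)\xrightarrow{\ \mathrm{pr}_0\ }X,$$
the first of which is Galois with group $\Delta$. We recall two standard consequences of the Bernstein presentation [Vi].

- For a smooth $\mathcal O[G(\mathbb Q_\ell)]$-module $\mathcal C$, the map $\mathcal C^{I^+}\to(\mathcal C_N)^{T\cap I^+}$ is bijective. The normalized action of $t\in T(\mathbb Q_\ell)$ on the Jacquet module corresponds to an invertible Hecke operator $[t]$. These operators act on $H^*(X_0(w),\mathcal F)$, functorially in the $\mathcal O[\Delta]$-module $\mathcal F$, with $T(\mathbb Z_\ell)$ acting through $\mathcal F$. For $\nu\in X_*$, we abbreviate $[\nu(\ell)]$ to $[\nu]$.
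- If $\ell^{1/2}\equiv1\pmod{p^i}$, the Iwahori–Hecke algebra modulo $p^i$ is the group algebra of $X_*\rtimes\mathcal W$. One then has $\mathrm{pr}_0^*\mathrm{pr}_{0*}=\sum_{s\in\mathcal W}s$ and $\mathrm{pr}_{0*}\mathrm{pr}_0^*=|\mathcal W|$. The ring $\mathcal O[X_*]^{\mathcal W}$ acts on the image of $\mathrm{pr}_0^*$ through the Satake isomorphism.

Let $\sigma$ be an element of the Weil group at $w$, with image $a\in\mathbb Q_\ell^\times$ under the reciprocity map sending $\mathrm{Frob}_w$ to a uniformizer. Put
$$P_{\gamma,\sigma}(\lambda)=\prod_{\nu\text{ weight of }r_\gamma}\big(\lambda-\omega^{1/2}(\sigma)[\nu(a)]\big).$$
Conventions differ between $r$ and its dual. We use the one for which the next statement holds.

**Proposition 1.1**

*(a) One has $P_{\gamma,\sigma}(\sigma)=0$ on $H^d(X_1(w),E(c))_\gamma$.*

*(b) Let $K'$ be a level which is hyperspecial at $\ell$, and let $\sigma=\mathrm{Frob}_w$. View $P_{\gamma,\sigma}$ as a polynomial over the spherical Hecke algebra. Then $P_{\gamma,\sigma}(\sigma)=0$ on $H^*(X_{K'},E(c))_\gamma$. The same holds with coefficients $\mathcal O(c)$ if $K'$ is sufficiently small away from $\ell$.*

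*Proof.* – Replacing $w$ by a conjugate, we may take $\gamma=1$. Part (b) is the Eichler–Shimura relation with torsion coefficients of [DHKZ, §1.4], after passing to the limit.

For (a), we use another result stated there. Up to a shift and a Tate twist by $d/2$, the cohomology modulo $p^k$ at infinite level at $\ell$ is obtained by applying the Hecke functor of $r$ to a sheaf on $\mathrm{Bun}_G$ and restricting to the neutral stratum. This is equivariant for $G(\mathbb Q_\ell)$ and the Weil group.

By [FS, Theorem X.0.1], that functor is the action of the vector bundle defined by $r$ on the stack of $L$-parameters. As in [Kos], the Cayley–Hamilton theorem for this bundle gives a polynomial killing $\sigma$, with coefficients in the Bernstein center over $\mathcal O$. Take $I^+$-invariants and pass to the limit. On the part of $H^d(X_1(w),\overline E(c))$ belonging to an irreducible representation $\pi'_\ell$, the element $\sigma$ is then killed by the characteristic polynomial of $\omega^{1/2}(\sigma)r(\varphi(\sigma))$, where $\varphi$ is the Fargues–Scholze parameter of $\pi'_\ell$.

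Now $\pi'_\ell$ is a constituent of a principal series, and $\varphi$ is the parameter of the inducing character [FS, Theorem I.9.6]. The coefficients of $P_{1,\sigma}$ are $\mathcal W$-invariant, so they act on the Jacquet module of $\pi'_\ell$ through that character. The two polynomials therefore agree. □

**Corollary 1.2** *After shrinking $K$ and enlarging $S$, there is a spherical Hecke operator $\theta$ at a prime of $S$ which acts on $\pi^K$ by a nonzero scalar and kills $H^{2c}(X_1(w),\mathcal O(c))^{\Gamma_L}$ for every split place $w$.*

*Proof.* – Fix a split place above a prime $q$, with Frobenius $\sigma$. Shrink $K$ away from $q$ so that Proposition 1.1(b) applies integrally, and add $q$ to $S$. However $L$ is enlarged afterwards, some power $\sigma^f$ lies in $\Gamma_L$. Let $\theta$ be the resultant of $P_{1,\sigma}(\lambda)$ and $\lambda^f-1$. It kills the invariants of $\sigma^f$. It acts on $\pi^K$ by $\pm\det(\sigma^f-1\mid V)$, which is nonzero because $V$ has weight $-1$. □

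Let $L'/\mathbb Q_p$ be a finite extension. We say that an $\mathcal O[\Gamma_{L'}]$-module has *type $[a,b]$* if it is a subquotient of a lattice in a semistable representation with Hodge–Tate weights in $[a,b]$.

**Lemma 1.3** *After enlarging $L$ and $S$, there is a finite extension $L'/\mathbb Q_p$ containing the completions of $L$ such that, for every split place $w$ and every embedding $L\to L'$:*

*(a) $X_1(w)$ has a smooth projective model over $\mathcal O_L[1/S\ell]$;*

*(b) $H^d(X_1(w),E)$ is semistable over $L'$;*

*(c) $H^d(X_1(w),\mathcal O)_{\rm tors}$ has a filtration of length less than $2^d$ whose graded pieces have type $[0,d-1]$.*

*Proof.* – Choose a datum of Hodge type with the same adjoint datum. The Hecke translates of the image of its Shimura variety cover the adjoint Shimura variety. Taking fibre products gives a finite étale cover $X'\to X_L$ and an abelian scheme $\mathcal A/X'$ with the following property: for every $\ell$, the $\ell$-adic local system on $X'$ defined by $\mathrm{Lie}\,G^{\rm ad}$ is a subquotient of $\mathrm{End}(V_\ell\mathcal A)$.

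Since $G^{\rm ad}$ is anisotropic, the integral models obtained by normalizing Siegel moduli spaces are projective [MP, Theorem 1]. Thus $\mathcal A$ extends to an abelian scheme on a normal projective model $\mathscr X'$ over $\mathcal O_L[1/n]$, for some $n$ prime to $p$.

An element of $K_\ell$ acting trivially on $\mathrm{Lie}\,G^{\rm ad}$ is central, so it acts trivially on $K_\ell/I_1$. Hence $X'\times_XX_1(w)$ extends to a finite étale cover of $\mathscr X'[1/\ell]$. This gives (a), once $S$ is so large that $\mathscr X'[1/S]$ is finite étale over a smooth projective model of $X$.

Fix successive smooth hyperplane sections $X=X^{(d)}\supset\dots\supset X^{(0)}$, and let $D_j$ be the preimage of $X^{(j)}$ in $X_1(w)$. By de Jong's theorem, over a finite extension of $\mathbb Q_p$, each $X^{(j)}$ has an alteration with a projective strictly semistable model mapping to $\mathscr X'$. These choices do not depend on $w$. Pulling back the étale cover gives a semistable alteration of $D_j$. By Tsuji's comparison theorem, all the $H^*(D_j,E)$ are semistable over a single field $L'$. This proves (b).

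For (c), we show by induction that $H^j(D_j,\mathcal O)_{\rm tors}$ has a filtration of length less than $2^j$ with pieces of type $[0,j-1]$. It is zero for $j=0$. For $j>0$ and $k$ large, it is a quotient of $H^{j-1}(D_j,\mathcal O/p^k)$. By the weak Lefschetz theorem, this embeds in $H^{j-1}(D_{j-1},\mathcal O/p^k)$, which is filtered by
$$H^{j-1}(D_{j-1},\mathcal O)_{\rm tors},\qquad\big(H^{j-1}(D_{j-1},\mathcal O)/{\rm tors}\big)/p^k,\qquad H^j(D_{j-1},\mathcal O)_{\rm tors}.$$
The second module has type $[0,j-1]$. By Poincaré duality, the third is the Pontryagin dual of the first, twisted by $1-j$. This operation preserves type $[0,j-1]$, so the induction hypothesis concludes. □

## 2. Special cycles as norms

Every special subvariety comes from a Shimura subdatum, whose group $H$ may be assumed to contain $Z^\circ$. We then say that it has *type $H$*.

**Notation** For $g\in G(\overline{\mathbb Q})$, let $T_g\subset T$ be the image of $B\cap g^{-1}Hg$ under $B\to T$. It contains $Z^\circ$.

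We show that the groups $T_g$ with non-central identity component are the only obstruction to lifting a special cycle along $\mathrm{pr}_1$.

**Lemma 2.1** *The variety $Y=H\backslash G$ over $\overline{\mathbb Q}$ has a finite filtration by closed $B$-stable subsets with the following property. Each successive difference $Y_j$ carries a map $f:Y_j\to\mathbb G_m^s$ whose coordinates are $B$-eigenfunctions and whose nonempty fibres are $N$-orbits. The common kernel $T_j\subset T$ of the eigencharacters equals $T_g$ for every $Hg\in Y_j$.*

*Proof.* – By Noetherian induction, it suffices to construct $f$ on a dense open $B$-stable subset of an irreducible closed $B$-stable subset $Y_0$. Note that $Y_0$ is affine, since $H$ is reductive.

By Rosenlicht's theorem, finitely many $N$-invariant rational functions separate the $N$-orbits in a dense open $N$-stable subset of $Y_0$. Because $N$ is unipotent, they are quotients of invariant regular functions, and some nonzero invariant regular function vanishes outside that open subset. Let $f_1,\dots,f_s$ be the nonzero $T$-eigencomponents of all these regular functions.

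The general fibre of $f=(f_1,\dots,f_s)$ is one $N$-orbit. The points of $\overline{f(Y_0)}$ whose fibre is one orbit form a $T$-stable set. The preimage of the intersection of its interior with $\mathbb G_m^s$ is the required open subset. Finally, $t\in T$ fixes $f(y)$ exactly when $yt\in yN$, which gives the last assertion. □

**Proposition 2.2** *Let $z\subset X$ be a special subvariety of type $H$. Choose a cocharacter of each $T_j$ whose identity component is not central. After enlarging $L$ and $S$, there exist an integer $n\ge1$, finitely many positive multiples $\nu_1,\dots,\nu_b$ of the chosen cocharacters, and integers $m_1,\dots,m_b$, with the following property. For every split place $w$, there is a cycle $z_w$ on $X_1(w)_L$, with coefficients in $\mathcal O$, such that*
$$\mathrm{pr}_{1*}z_w=n\prod_{a=1}^b\big([\nu_a]-\ell^{m_a/2}\big)\,\mathrm{pr}_0^*z.\tag{1}$$

*Proof.* – Up to a positive multiple, $z$ is the direct image of a geometric component $C$ of a finite level Shimura variety for $H$, translated by an element of $G(\mathbb A_f)$. We may assume that this element is supported in $S$, and that $C$ and the data of Lemma 2.1 are defined over $L$. Write $k=\mathbb Q_\ell$.

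The group $H(\mathbb A_f)$ acts transitively, through an abelian quotient, on the components of its tower [De, §2.1]. Hence the stabilizer $H'\subset H(k)$ of $C$ is normal, and its index divides the number $h$ of components at our fixed level.

Let $C_\infty$ be the preimage of $C$ at infinite level at $\ell$, and put $\mathcal C=C_c^\infty(H'\backslash G(k),\mathcal O)$. To the characteristic function of $H'gK'_\ell$, attach the direct image of $C_\infty/(H'\cap gK'_\ell g^{-1})$ at level $K^\ell K'_\ell$, under translation by $g$. By neatness, compact open subgroups act freely on both towers, so this rule is compatible with pullback. It defines a $G(k)$-equivariant map from $\mathcal C$ to the $L$-rational cycles on the tower. The characteristic function of $H'K_\ell$ goes to a positive multiple of $z$.

Let $\Delta'=T(\mathbb F_\ell)/Z^\circ(\mathbb F_\ell)$, which surjects onto $\Delta$. It suffices to kill
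$$\hat H^0(\Delta',\mathcal C^{I^+})=\mathcal C^I/\mathrm{Norm}(\mathcal C^{I^+})$$
by an operator of the shape appearing in (1). Let $Y'_j$ be the preimage of $Y_j(k)$ in $H'\backslash G(k)$. Since the Jacquet functor is exact, $\mathcal C^{I^+}$ is filtered by the $T(k)$-modules
$$J_j=\big(C_c^\infty(Y'_j,\mathcal O)_N\big)^{T\cap I^+}.$$
Tate cohomology is exact in the middle, so it is enough to kill each $\hat H^0(\Delta',J_j)$ and multiply the operators.

*Case 1: $T_j^\circ=Z^\circ$.* Compose $f$ with the map $k^\times\to k^\times/\ell^{\mathbb Z}(1+\ell\mathbb Z_\ell)$ in each coordinate. We obtain a locally constant map $Y'_j\to(\mathbb F_\ell^\times)^s$ which is invariant under $N(k)(T\cap I^+)$. It is equivariant for a homomorphism $\Delta'\to(\mathbb F_\ell^\times)^s$, whose kernel has order $n_j$ dividing $[T_j:Z^\circ]$.

Choose coset representatives for the image of this homomorphism, and let $\psi$ be the pullback of their characteristic function. Multiplication by $\psi$ is an endomorphism of $J_j$ satisfying $\sum_{\delta\in\Delta'}\delta\psi\delta^{-1}=n_j$. Thus $[T_j:Z^\circ]$ kills $\hat H^0(\Delta',J_j)$.

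*Case 2: $T_j^\circ$ is not central.* Let $\nu_0$ be the chosen cocharacter and let $\nu=h\nu_0$. Unipotent groups over $k$ have trivial $H^1$, so each nonempty fibre of $f$ on $Y_j(k)$ is one $N(k)$-orbit. Each fibre on $Y'_j$ is therefore a finite union of open and closed orbits.

Let $y'\in Y'_j$ lie above $y$. Some element of $\nu_0(\ell)N(k)$ fixes $y$. Its $h$-th power $u\in\nu(\ell)N(k)$ fixes $y'$. Hence $\nu(\ell)$ preserves the orbit of $y'$. Integration identifies the $N(k)$-coinvariants of the functions on this orbit with $\mathcal O$, and $\nu(\ell)$ acts on them by
$$\big|\det(\mathrm{Ad}\,u\mid\mathrm{Lie}\,N/\mathrm{Lie}\,N_y)\big|^{\pm1}.$$
After normalization, this scalar is $\ell^{m/2}$ with $|m|\le m_0:=3\sum_{\alpha>0}|\langle\alpha,\nu\rangle|$.

A function which vanishes in the coinvariants of every fibre of $f$ vanishes in the coinvariants of $Y'_j$. Indeed, a relation on one fibre extends to nearby fibres, and the support is compact. So $\prod_{|m|\le m_0}([\nu]-\ell^{m/2})$ kills $J_j$. □

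**Remark** The image of $\mathrm{pr}_{1*}$ is stable under the operators $[\nu]$. By taking products, (1) therefore extends to $\mathcal O$-linear combinations of special subvarieties of any types.

## 3. Ramified deformations of a special class

Fix a nonzero special class $x_V=e_0\mathrm{AJ}(e_0z)\in H^1(L,V)$. We may assume that $z$ has coefficients in $\mathcal O$ and that $e_0$ is supported in $S$.

The central character of $\pi$ has finite order on $Z^\circ(\mathbb A_f)$. After enlarging $L$, the Zariski closure $\mathcal G$ of $\rho(\Gamma_L)$ is therefore a connected subgroup of $\hat G^{\rm der}$. After conjugation, it has a maximal torus $\mathcal T\subset\hat T$. In this section and the next, we assume the following.

- (M1) $\mathcal G$ acts absolutely irreducibly through $r$, and the weights of $r$ restrict to distinct nontrivial characters of $\mathcal T$.
- (M2) For each type $H$ occurring in $z$, every $T_g$ with non-central identity component has a cocharacter which, as a character of $\hat T$, is nontrivial on $\mathcal T$.

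Since $\rho_\pi(\Gamma_{\mathbb Q})$ normalizes $\mathcal G$, (M1) also holds for every $r_\gamma$. We apply Proposition 2.2 with the cocharacters given by (M2).

**Notation** Let $\mathfrak g=\mathrm{Lie}\,\hat G^{\rm der}$, with $\Gamma_{\mathbb Q}$ acting by $\mathrm{Ad}\,\rho_\pi$. The $r_\gamma$ define an equivariant map
$$\mathfrak g\to\mathfrak e:=\bigoplus_\gamma\mathrm{End}(V_\gamma).$$
It is injective, because the Hodge cocharacter is nontrivial on each $\mathbb Q$-simple factor of $G^{\rm ad}$.

**Lemma 3.1**

*(a) The $p$-adic Lie group $\rho(\Gamma_L)$ has semisimple Lie algebra. The group $\rho(\Gamma_{L(\mu_{p^\infty})})$ is Zariski dense in $\mathcal G$, and some $\sigma_0\in\Gamma_L$ satisfies $\rho(\sigma_0)=1$ and $\omega(\sigma_0)\ne1$.*

*(b) One has $\mathfrak g^{\mathcal G}=0$, and every nonzero $\mathcal G$-subquotient of $\mathfrak e$ has a nonzero $\mathcal T$-fixed vector.*

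*Proof.* – The Lie algebras of $\rho(\Gamma_L)$ and $\mathcal G$ act faithfully and semisimply on $\mathbf V$, so they are reductive. Their centers act on each $V_\gamma$ by scalars of trace zero, so they vanish. The same reasoning gives $\mathfrak g^{\mathcal G}=0$.

A semisimple Lie algebra has no nonzero abelian quotient. Hence the image of $(\rho,\omega)$ is open in $\rho(\Gamma_L)\times\mathbb Z_p^\times$, and (a) follows. Finally, the center of $\mathcal G$ acts trivially on $\mathfrak e$, and every irreducible representation of an adjoint group has the weight zero. □

**Definition** An element $g\in\Gamma_L$ is *generic* if $\rho(g)$ is conjugate in $\mathcal G(\overline E)$ to some $t\in\mathcal T$ such that:

- each $r_\gamma(t)$ has distinct eigenvalues, all different from $1$;
- $\nu_a(t)\ne1$ for every $\nu_a$ appearing in (1).

Let $\Omega$ be the set of generic $g$ with $\omega(g)=1$. It is nonempty by (M1), (M2) and Lemma 3.1.

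Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. Limits and the words "almost all $i$" refer to $\mathcal U$. Let $\Gamma_L^*\subset\Gamma_{\mathbb Q}^*$ be the ultrapowers of the Galois groups. For $\sigma=(\sigma_i)$, let $\bar\sigma$ be its limit in the Galois group of the maximal extension unramified outside $S$.

A map from an ultraproduct to a finite-dimensional $E$-vector space is a *bounded limit* if it has the form $(y_i)\mapsto\lim f_i(y_i)$, where the $f_i$ are uniformly bounded functions.

**Lemma 3.2** *Let $Q_i$ be $\mathcal O[\Gamma_{L'}]$-modules of type $[a,b]$, and let $U$ be a finite-dimensional representation of $\Gamma_{L'}^*$. Suppose that $\Lambda:\prod_{\mathcal U}Q_i\to U$ is an equivariant $\mathcal O$-linear bounded limit whose image spans $U$. Then the diagonal action of $\Gamma_{L'}$ on $U$ is continuous and semistable, with weights in $[a,b]$.*

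*Proof.* – Write $\Lambda=\lim\Lambda_i$. Its image is a stable lattice $U^\circ$. Fix $k$. For almost all $i$, the function $\Lambda_i$ reduces to a linear surjection $Q_i\to U^\circ/p^k$ with Galois-stable kernel. Indeed, a sequence of counterexamples would contradict the corresponding property of $\Lambda$.

There are only finitely many continuous actions of $\Gamma_{L'}$ on $U^\circ/p^k$. One of them arises for almost all $i$, and it is the diagonal action. Thus every $U^\circ/p^k$ has type $[a,b]$. By Liu's theorem [Li], a lattice with this property is semistable with weights in $[a,b]$. □

Let $W\ne0$ be a quotient of $\mathbf V$ by a subspace stable under $\Gamma_{\mathbb Q}$ and $\mathfrak g$. It contains every $r_\gamma$, so $\mathfrak g$ acts faithfully on it. Let $x$ be a cocycle representing the image of $x_V$ in $H^1(\mathbb Q,W)$.

Then $\Gamma_{\mathbb Q}$ acts on $W$ by the affine maps $v\mapsto\sigma v+x(\sigma)$. Let $M=W\oplus\mathfrak g$ be the space of affine maps $v\mapsto av+b$ with $a\in\mathfrak g$, endowed with the adjoint action
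$$\sigma(b,a)=\big(\sigma b-(\sigma a)x(\sigma),\ \sigma a\big).\tag{2}$$
There is an exact sequence $0\to W\to M\to\mathfrak g\to0$. For $g\in\Omega$, the map $M^g\to\mathfrak g^g$ is bijective, because $g-1$ is invertible on $W$.

**Proposition 3.3** *The representation $M$ is de Rham, and $x\in H^1_f(\mathbb Q,W)$. If $y$ is a cocycle with class in $H^1_f(\mathbb Q,M^*(1))$, then $y(g)$ vanishes on $M^g$ for every $g\in\Omega$.*

*Proof.* – Fix $g\in\Omega$. After enlarging $E$ and conjugating, we have $\rho(g)=t\in\mathcal T(E)$. By genericity, $t$ is regular and has trivial stabilizer in $\mathcal W$. Thus $\mathfrak g^g$ is spanned by the roots of $G$, viewed in $X^*(T)\otimes E=\mathrm{Lie}\,\hat T$. Fix such a root $\alpha$. We will show that $y(g)$ kills its lift to $M^g$.

*Step 1: Construction of a deformation of $V$.*

By Chebotarev's theorem, choose split places $w_i\mid\ell_i$ and Frobenius elements $\phi_i$ at $w_i$ such that $\bar\phi=g$ and $\ell_i^{1/2}\equiv1\pmod{p^i}$. Arrange that $\phi_i$ corresponds to $\ell_i$ under reciprocity. Choose an inertia element $\iota_i$ corresponding to a primitive root $u_i$ modulo $\ell_i$.

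Let $\mathcal F_i=(\mathcal O/p^i)[\epsilon]$, with $\epsilon^2=0$, on which $\delta\in\Delta$ acts by $1+\epsilon\log_{u_i}\alpha(\delta)$. Put
$$A=\Big(\prod_{\mathcal U}\mathcal O/p^i\Big)[1/p],\qquad\mathcal H=\Big(\prod_{\mathcal U}H^*(X_0(w_i),\mathcal O/p^i(c))\Big)[1/p],$$
and define $\widetilde{\mathcal H}$ in the same way with coefficients $\mathcal F_i(c)$. The ring $A$ is a local $E$-algebra with residue field $E$. By Section 1, $\mathcal H$ is an $A[X_*\rtimes\mathcal W]$-module, and $\mathrm{pr}_0^*$ identifies $H^*(X,E(c))\otimes A$ with $\mathcal H^{\mathcal W}$.

The map $\hat T\to\hat T/\mathcal W$ is a $\mathcal W$-torsor near $t$. The Satake parameters of $\pi$ at the $w_i$ therefore lift to a point $\mathbf t\in\hat T(A)$ reducing to $t$. Moreover, $A[X_*]$ acts on $A[X_*]\,\mathrm{pr}_0^*(V\otimes A)$ through its quotient $\prod_{s\in\mathcal W}A$, given by evaluation at the points $s\mathbf t$.

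For each $s\ne1$ in $\mathcal W$, choose $\chi_s\in X_*$ with $\chi_s(t)\ne(s\chi_s)(t)$. Starting from $\sum_ss$, apply successively the operations $\eta\mapsto\eta[\chi_s]-[s\chi_s]\eta$. Each one removes the coefficient of $s$, and the result is $\partial=\prod_{s\ne1}([\chi_s]-[s\chi_s])$. Hence $\partial\mathcal H\subset A[X_*]\mathcal H^{\mathcal W}$, and $\partial(\mathbf t)$ is a unit.

Choose a multiple $f$ of $\partial$ in $A[X_*]$ with $f(\mathbf t)=1$ and $f(s\mathbf t)=0$ for $s\ne1$. Then $e=fe_0$ is a projector from $\mathcal H$ onto the $\mathbf t$-eigenspace of $A[X_*]\,\mathrm{pr}_0^*(V\otimes A)$. The map
$$e\,\mathrm{pr}_0^*:V\otimes A\to e\mathcal H$$
is surjective. It is also injective, since composing it with $\sum_ss$ gives $\mathrm{pr}_0^*$. In particular, $e\mathcal H$ is concentrated in degree $d$.

The long exact sequence for $0\to\mathcal O/p^i\to\mathcal F_i\to\mathcal O/p^i\to0$ shows that $(e^2-e)^2=0$ on $\widetilde{\mathcal H}$. So $\tilde e=3e^2-2e^3$ is idempotent there, and
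$$0\to V\otimes A\to\tilde e\widetilde{\mathcal H}\to V\otimes A\to0$$
is exact. Thus $\widetilde V=\tilde e\widetilde{\mathcal H}\otimes_AE$ is a free $E[\epsilon]$-module, with an action of $\Gamma_L^*$ lifting its action on $V$ through $\sigma\mapsto\bar\sigma$. By Schur's lemma, Hecke operators commuting with $\tilde e$ act on $\widetilde V$ by scalars in $E[\epsilon]$.

*Step 2: The special class lifts to $\widetilde V$.*

Put $Q_i=H^d(X_1(w_i),\mathcal O(c))$ and $R_i=H^d(X_0(w_i),\mathcal F_i(c))$. The homomorphism $\mathcal O[\Delta]\to\mathcal F_i$ gives maps $Q_i\to R_i$ lifting $\mathrm{pr}_{1*}$ modulo $p^i$. Applying $\tilde e$, we obtain
$$\Lambda:\prod_{\mathcal U}Q_i\to\prod_{\mathcal U}R_i\to\widetilde V.$$
This is a bounded limit. To see it, represent an $A$-basis of $\tilde e\widetilde{\mathcal H}$ by sequences $(b_{j,i})_i$, and a $p$-power multiple of $\tilde e$ by endomorphisms $\tilde e_i$ of $R_i$. There is an integer $k$ such that $p^k\tilde e_iR_i\subset\sum_j\mathcal Ob_{j,i}$ for almost all $i$. Otherwise, choosing in each $R_i$ an element which requires the largest $k$ would produce an element outside the $A$-span of the basis. Choosing coordinates in these sums gives the required uniformly bounded functions.

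By Corollary 1.2, the cycle $\theta z_{w_i}$ is homologically trivial with integral coefficients. Let $\kappa_i:\Gamma_L\to Q_i$ be its Abel–Jacobi cocycle. It is unramified outside $S\ell_i$ by Lemma 1.3(a). Put $\tilde x_V(\sigma)=\Lambda\big((\kappa_i(\sigma_i))_i\big)$. By (1), its reduction modulo $\epsilon$ is cohomologous to
$$n\,\theta(\pi)\prod_a(\nu_a(t)-1)\cdot x_V(\bar\sigma).$$
The constant is nonzero, so we may rescale $\tilde x_V$ to a lift of $x_V$.

In particular, the image of $\Lambda$ spans a nonzero submodule of $V$ modulo $\epsilon$, hence all of $V$. Its span is stable under $\epsilon$, because $([\alpha^\vee(u_i)])_i$ acts by $1+2\epsilon$. So the image of $\Lambda$ spans $\widetilde V$.

*Step 3: $\Lambda$ kills the torsion.*

Let $U\subset\widetilde V$ be spanned by the image of $\prod_{\mathcal U}(Q_i)_{\rm tors}$. Apply Lemma 3.2 to the graded pieces in Lemma 1.3(c). For every embedding $L\to L'$, it shows that $U(-c)$ is a successive extension of semistable representations with weights in $[0,d-1]$.

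If $U\ne0$, then $V$ is a subquotient of $U$, since $V$ is irreducible. But by (H) and the de Rham comparison theorem, $V(-c)$ has the weight $d$ for some embedding. Hence $U=0$. Consequently, relations between Galois and Hecke operators on the spaces $Q_i[1/p]$ pass to $\widetilde V$.

*Step 4: The deformation takes place in $\mathfrak g$.*

Choose trivializations $\widetilde V_\gamma=V_\gamma[\epsilon]$. Then $\sigma\in\Gamma_{\mathbb Q}^*$ acts on $\widetilde{\mathbf V}=\mathrm{Ind}\,\widetilde V$ by $(1+\epsilon\Psi(\sigma))\bar\sigma$, for a bounded cocycle $\Psi$ with values in $\mathfrak e$. We will twice use the following fact, which follows by diagonalizing over $E[\epsilon]$.

$(*)$ Let $D$ be an invertible diagonal matrix with distinct entries $D_\nu$. If $(1+\epsilon\Psi)D$ is killed by $\prod_\nu\big(\lambda-D_\nu(1+\epsilon a_\nu)\big)$, then the diagonal entries of $\Psi$ are the $a_\nu$.

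Let $\sigma\in\Gamma_L^*$ be such that $\bar\sigma$ is generic, with $\rho(\bar\sigma)$ conjugate to $t'\in\mathcal T$. Choose Frobenius elements at split places above primes $q_i\ne\ell_i$, which act as $\sigma_i$ on the finite module $\mathrm{Ind}\,R_i$ and have limit $\bar\sigma$.

The spherical Hecke algebras at the $q_i$ act on $\widetilde V$ through a point of $(\hat T/\mathcal W)(E[\epsilon])$. This point lifts to $t'(1+\epsilon a)$, with $a\in\mathrm{Lie}\,\hat T$. The group $Z^\circ(\mathbb A_f)$ acts on all the $X_1(w_i)$ through one finite quotient, so $a$ is killed by $X_*(Z^\circ)$. In other words, $a\in\mathfrak g$. By Proposition 1.1(b) and $(*)$, the diagonal part of $\Psi(\sigma)$ is $a$. Thus $\Psi(\sigma)$ vanishes in the $\bar\sigma$-coinvariants of $\mathfrak e/\mathfrak g$.

If $h\in\Gamma_L^*$ satisfies $\rho(\bar h)=1$, then $\Psi(h)=\Psi(h\sigma)-\Psi(\sigma)$ also vanishes in these coinvariants. The elements $\Psi(h)$ therefore span a $\mathcal G$-submodule of $\mathfrak e/\mathfrak g$ with no $\mathcal T$-fixed vector. It is zero by Lemma 3.1(b).

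So $\Psi$ modulo $\mathfrak g$ is a bounded cocycle on the compact $p$-adic Lie group $\Gamma_{\mathbb Q}/\ker\rho$. It is continuous, since subgroups of finite index in such a group are open. It is a coboundary by Lazard's theorem and Whitehead's lemma, since the Lie algebra is semisimple. After changing the trivializations, $\Psi$ takes its values in $\mathfrak g$.

The deformation now descends to $W[\epsilon]$. By Step 2 and Shapiro's lemma, $x$ lifts to a cocycle $x(\bar\sigma)+\epsilon x'(\sigma)$ for the deformed action. Comparing with (2), we see that
$$\xi(\sigma)=\big(x'(\sigma)-\Psi(\sigma)x(\bar\sigma),\ \Psi(\sigma)\big)$$
is a cocycle $\Gamma_{\mathbb Q}^*\to M$.

*Step 5: Local properties of $\xi$.*

By Step 2, $\xi$ is a bounded limit of continuous functions on $\Gamma_{\mathbb Q}$, the $i$-th of which is unramified outside $S\ell_i$. Choose a stable lattice $M^\circ$ containing its values. As in Lemma 3.2, for fixed $k$ and almost all $i$, these functions reduce to cocycles $\xi_{i,k}:\Gamma_{\mathbb Q}\to M^\circ/p^k$.

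For $v\in S$, let $\xi_v$ be the restriction of $\xi$ to the diagonal copy of $\Gamma_{\mathbb Q_v}$. There are only finitely many continuous local cocycles modulo $p^k$. So $\xi_v$ is continuous, and it agrees modulo $p^k$ with $\xi_{i,k}$ for almost all $i$.

We claim that $\xi_v\in H^1_f(\mathbb Q_v,M)$. By (P), the representations $W^*(1)$ and $\mathfrak g^*(1)$ are pure of weights $-1$ and $-2$. Hence $H^0(\mathbb Q_v,M^*(1))=0$ for $v\ne p$, and $D_{\rm cris}(M^*(1))^{\varphi=1}=0$. It follows that $H^1_f=H^1$ away from $p$, and that $H^1_f=H^1_g$ at $p$ once $M$ is known to be de Rham [BK, §3]. The same equalities hold for $W$.

The extension of $E$ by $Q_i[1/p]$ defined by $\kappa_i$ is de Rham [NN, Theorem B]. A de Rham extension of semistable representations is semistable, so by Lemma 1.3(b) it is semistable over $L'$. Its weights are bounded independently of $i$. By Step 3 and Lemma 3.2, the extension of $E$ by $\widetilde{\mathbf V}$ is de Rham at $p$. So is its quotient $\widetilde{\mathcal E}$, the extension of $E$ by $W[\epsilon]$.

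Let $\mathcal E=\widetilde{\mathcal E}/\epsilon W$ be the extension defined by $x$. It is de Rham. Thus $x\in H^1_f(\mathbb Q,W)$, and $M\subset\mathrm{Hom}(\mathcal E,W)$ is de Rham. The image of $\xi_p$ in $H^1(\mathbb Q_p,\mathrm{Hom}(\mathcal E,W))$ is the class of $\widetilde{\mathcal E}$, so it dies after tensoring with $B_{\rm dR}$. An inclusion of de Rham representations splits after tensoring with $B_{\rm dR}$. Hence $\xi_p\in H^1_g(\mathbb Q_p,M)$, which proves the claim.

We next compute $\xi(\iota)$. The restriction of $\xi_{i,k}$ to inertia at $\ell_i$ is a homomorphism to a $p$-group. The tame relation and the congruence $\ell_i\equiv1\pmod{p^i}$ give $\xi(\iota)\in M^g$. In particular, $\Psi(\iota)$ is diagonal.

Apply Proposition 1.1(a) and $(*)$ to $\phi$ and to $\iota\phi$. Since $([\nu(u_i)])_i$ acts on $\widetilde V$ by $1+\epsilon\langle\alpha,\nu\rangle$, the diagonal entries of $\Psi(\iota)=\Psi(\iota\phi)-\Psi(\phi)$ are the $\langle\alpha,\nu\rangle$. So $\Psi(\iota)=\alpha$, and $\xi(\iota)$ is the lift of $\alpha$ to $M^g$.

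*Step 6: Reciprocity.*

Scale $y$ so that it pairs integrally with $M^\circ$. The local invariants of $2\,\xi_{i,k}\cup y$ add up to zero. They vanish at infinity and outside $S\ell_i$. For almost all $i$, they also vanish on $S$, because the local conditions $H^1_f$ for $M$ and $M^*(1)$ are orthogonal.

At $\ell_i$, the class $y$ is unramified, so the invariant is $2\langle y(\phi_i),\xi_{i,k}(\iota_i)\rangle$ up to a unit. Passing to the limit gives $2\langle y(g),\xi(\iota)\rangle\equiv0\pmod{p^k}$. This holds for every $k$, so $y(g)$ kills $\xi(\iota)$. □

## 4. Bounding the Selmer group: proof of Theorem A

With Theorem B in mind, we work over a totally real field $F\subset F_0$. We assume that $G=\mathrm{Res}_{F/\mathbb Q}G_0$ and that $r$ factors through the copy of $\hat G_0$ indexed by the inclusion of $F$. The choice $F=\mathbb Q$ is always allowed. Put $\mathfrak g_0=\mathrm{Lie}\,\hat G_0^{\rm der}$, so that $\mathfrak g=\mathrm{Ind}_F^{\mathbb Q}\mathfrak g_0$.

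**Proposition 4.1** *Assume (M1) and (M2). Let $W_0$ be a quotient of $\mathrm{Ind}_L^FV$ by a subspace stable under $\Gamma_F$ and $\mathfrak g_0$. Suppose that $W_0$ is an absolutely irreducible representation of $\Gamma_F$, and that the image $x$ of $x_V$ in $H^1(F,W_0)$ is nonzero. Then $W_0\simeq W_0^*(1)$ and $H^1_f(F,W_0)=E\cdot x$.*

*Proof.* – Define $M_0=W_0\oplus\mathfrak g_0$ by (2). The module attached in Section 3 to $\mathrm{Ind}_F^{\mathbb Q}W_0$ is $\mathrm{Ind}_F^{\mathbb Q}M_0$. By Shapiro's lemma, Proposition 3.3 therefore holds for $M_0$ over $F$. We drop the subscripts $0$ for the rest of the proof.

*Step 1: $H^1_f(F,M^*(1))$ embeds in $\mathrm{Hom}_{\Gamma_F}(W,W^*(1))$, and $H^1_f(F,\mathfrak g^*(1))=0$.*

Let $\Theta\subset\Gamma_L$ be the kernel of $(\rho,\omega)$. The element $\sigma_0$ of Lemma 3.1 is central in $\Gamma_F/\Theta$. It acts by scalars different from $1$ on $W$, $W^*(1)$ and $\mathfrak g^*(1)$. For these three modules, restriction to $\Theta$ is therefore injective on $H^1$. In particular, $x(\Theta)$ spans $W$.

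The spaces $\mathfrak g^g$, for $g\in\Omega$, span $\mathfrak g$. Indeed, their span is $\mathcal G$-stable and contains $\mathfrak g^{\mathcal T}$, so Lemma 3.1(b) applies to the quotient.

Let $y=(y_1,y_2)$ be a cocycle with class in $H^1_f(F,M^*(1))$, where $y_1$ and $y_2$ are its restrictions to $W$ and $\mathfrak g$. Then $y_1$ is a cocycle with values in $W^*(1)$. Suppose that $h\in\Theta$ satisfies $x(h)=0$ and $y_1(h)=0$. Then $h$ acts trivially on $M$. Applying Proposition 3.3 to $g$ and $hg$ shows that $y_2(h)$ kills $\mathfrak g^g$ for every $g\in\Omega$. Thus
$$h\in\Theta,\quad x(h)=0,\quad y_1(h)=0\quad\Longrightarrow\quad y_2(h)=0.\tag{3}$$

For $h,h'\in\Theta$ and $a\in\mathfrak g$, formula (2) gives
$$\langle y_2(hh'),a\rangle=\langle y_2(h)+y_2(h'),a\rangle+\langle y_1(h'),a\,x(h)\rangle.$$
Applying (3) to the commutator of $h$ and $h'$, we obtain
$$\langle y_1(h'),a\,x(h)\rangle=\langle y_1(h),a\,x(h')\rangle.$$
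This identity extends bilinearly to $\Theta^{\rm ab}\otimes_{\mathbb Z}E$. Since $\mathfrak gW=W$, it shows that $y_1$ vanishes on the kernel of $x$ in that space. Hence $y_1=\beta\circ x$ on $\Theta$, for a unique $\Gamma_F$-equivariant map $\beta:W\to W^*(1)$. This map depends linearly on the class of $y$.

If $\beta=0$, then $y_1$ is a coboundary, and we may assume that $y_1=0$. Then $y_2$ is a cocycle with values in $\mathfrak g^*(1)$, and $y_2(g)$ kills $\mathfrak g^g$ for every $g\in\Omega$. Comparing $g$ and $hg$ shows that $y_2$ vanishes on $\Theta$, so $y_2$ is a coboundary. The same argument applies to any class in $H^1_f(F,\mathfrak g^*(1))$.

*Step 2: $\dim H^1_f(F,M)=\dim H^1_f(F,M^*(1))$.*

For a de Rham representation $U$ of $\Gamma_F$ with finite ramification, put
$$\chi(U)=\sum_{F\hookrightarrow\overline E}\#\{\text{negative Hodge–Tate weights of }U\}-\sum_{v\mid\infty}\dim H^0(F_v,U),$$
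counting weights with multiplicity. This is additive in exact sequences. If $U$ and $U^*(1)$ have no invariants, global duality [FPR, II.2.2] gives
$$\dim H^1_f(F,U)-\dim H^1_f(F,U^*(1))=\chi(U).$$
This applies to $\mathfrak g$ and to $M$. By Step 1, $\chi(\mathfrak g)\ge0$.

Let $n_+$ be the number of positive roots of $\mathfrak g$. A Hodge–Tate grading of $\mathfrak g$ is a Lie algebra grading, so its negative part has dimension at most $n_+$. On the other hand, the fixed space of an involution of $\mathfrak g$ has dimension at least $n_+$. Equality holds exactly when the involution acts by $-1$ on some Cartan subalgebra over $\overline E$. It follows that $\chi(\mathfrak g)=0$, and that every complex conjugation acts by $-1$ on a Cartan subalgebra.

Such a complex conjugation exchanges the weight spaces of $W$ of opposite weights. The weight zero does not occur, because $W$ is a sum of nontrivial minuscule representations. So each complex conjugation fixes a subspace of dimension $\frac12\dim W$.

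The symmetry of the weights also shows that $W$ is self-dual as a $\mathfrak g$-module. Thus $W\simeq W^*(1)$ on $\Gamma_L$, and exactly half of its Hodge–Tate weights are negative. Therefore $\chi(W)=0$, and $\chi(M)=0$.

*Step 3: Conclusion.*

Since $\mathfrak g$ has no invariants, $H^1_f(F,W)$ injects into $H^1_f(F,M)$. It contains $x\ne0$. Hence
$$1\le\dim H^1_f(F,W)\le\dim H^1_f(F,M^*(1))\le\dim\mathrm{Hom}_{\Gamma_F}(W,W^*(1))\le1,$$
and equality holds throughout. □

*Proof of Theorem A.* – Here $\mathcal G=\hat G^{\rm der}$. Condition (M1) holds because $r$ is irreducible, minuscule and nontrivial on this group. Condition (M2) holds for every $H$, since a non-central cocharacter of $T$ is nontrivial on $\mathcal T$.

The representation $W$ is a quotient of $\mathbf V$. The kernel is stable under $\mathcal G$, hence under $\mathfrak g$. So Proposition 4.1 applies with $F=\mathbb Q$.

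If $F_0$ is the reflex field of the adjoint datum, the $r_\gamma$ for $\gamma\in\Gamma_{\mathbb Q}/\Gamma_{F_0}$ are pairwise non-isomorphic on $\hat G^{\rm der}$. Then $\mathrm{Ind}_{F_0}^{\mathbb Q}V$ is absolutely irreducible, and the last assertion follows from Shapiro's lemma. □

## 5. Orthogonal Shimura varieties: proof of Theorem B

Let $G=\mathrm{Res}_{F/\mathbb Q}\mathrm{SO}(\mathsf V)$. Its center is trivial, so every prime $p$ is allowed. Its reflex field is $F$, and $d=2m-1$. We fix an isomorphism $\overline E\simeq\mathbb C$ and take $E$ large enough.

**Lemma 5.1** *Under the hypotheses of Theorem B, $\pi$ occurs only in degree $d$, it is of stable type, and $V\simeq\rho_\Pi$.*

*Proof.* – The parameter $\Pi$ is simple and generic. By [Is, Theorem 1.2], the automorphic representations with this parameter are the members of its global packet, each with multiplicity one. At the indefinite place, the packet consists of the discrete series with trivial infinitesimal character. Matsushima's formula shows that $\pi$ occurs only in degree $d$, and once in each of the $2m$ Hodge types. This gives (H).

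The representation $\rho_\Pi$ takes values in $\mathrm{GSp}_{2m}$ with multiplier $\omega$, and it is pure at every finite place ([BLGGT, Theorem 2.1.1] and [Ca]). By Shapiro's lemma, it defines $\rho_\pi$. Both (L) and (P) will follow once we identify $V$ with $\rho_\Pi$.

By the Eichler–Shimura relation at all good places [DHKZ] and Chebotarev's theorem, the action of every $\sigma\in\Gamma_F$ on $V$ is killed by the characteristic polynomial of $\rho_\Pi(\sigma)$. For some embedding, $V$ has $2m$ distinct Hodge–Tate weights. By Sen's theorem, elements with distinct eigenvalues on $V$ are thus Zariski dense in the image of a small open subgroup acting on $V\oplus\rho_\Pi$. The two characteristic polynomials agree on that subgroup. By our irreducibility assumption, $V\simeq\rho_\Pi\otimes\eta$ for a character $\eta$ of finite order.

For every element $(u,\zeta)$ of the Zariski closure of the image of $(\rho_\Pi,\eta)$, the set of eigenvalues of $u$ is stable under multiplication by $\zeta$. Each connected component contains an element which normalizes a Borel pair of the identity component. This element commutes with the sum of the positive coroots. Multiplying it by a large value of that cocharacter gives an element with only one eigenvalue of maximal absolute value, the one on the highest weight line. So $\zeta=1$ on every component, and $\eta=1$. □

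*Proof of Theorem B.* – We check (M1) and (M2). The irreducibility in (M1) is our assumption. By Sen's theorem, after extending scalars, $\mathrm{Lie}\,r(\mathcal G)$ contains an element with eigenvalues $\pm\frac12,\dots,\pm\frac{2m-1}2$. So the weights of $r$ on $\mathcal T$ are distinct and nontrivial, and (M1) holds.

For (M2), it suffices to show that every $T_g$ of positive dimension has a cocharacter which is a weight of some $r_\gamma$. Over $\overline{\mathbb Q}$, all the groups are products over the embeddings of $F$, so we may work in one factor.

After conjugating, suppose that a Borel subgroup $B'$ of $\mathrm{SO}(\mathsf V)$ meets $\mathrm{SO}(\mathsf U^\perp)$ in a group containing a nontrivial torus. The nontrivial weight spaces of this torus lie in $\mathsf U^\perp$. Embed it in a maximal torus $T'$ of $B'$. Then $T'$ has a pair of dual isotropic eigenlines inside $\mathsf U^\perp$.

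Consider the cocharacter which scales these two lines inversely and fixes their orthogonal complement. It takes values in $T'\cap\mathrm{SO}(\mathsf U^\perp)$, and it is a weight of the standard representation of the dual group $\mathrm{Sp}_{2m}$. This proves (M2).

Finally, $V$ is a quotient of $\mathrm{Ind}_L^FV$, compatibly with the action of $\mathfrak g_0=\mathfrak{sp}(V)$. Proposition 4.1 with $W_0=V$ completes the proof. □

**Remarks**

(i) Theorem B allows small monodromy groups. For instance, $\rho_\Pi$ may be the self-dual Tate twist of $\mathrm{Sym}^{2m-1}$ of a modular elliptic curve without complex multiplication.

(ii) When the monodromy is dense, Lemma 5.1 and Theorem A cover all other special cycles on these varieties, such as the unitary cycles of [Co], with arbitrary Artin twists. Being of stable type is preserved by products of Shimura data. Theorem A therefore also covers all special cycles of codimension $c$ on a product of an odd number of these varieties, provided the joint monodromy is dense.

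## References

[BG] K. Buzzard, T. Gee, *The conjectural connections between automorphic representations and Galois representations*, LMS Lecture Notes 414 (2014).

[BK] S. Bloch, K. Kato, *L-functions and Tamagawa numbers of motives*, The Grothendieck Festschrift I (1990).

[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).

[BT] A. Burungale, Y. Tian, *Notes on the p-converse to the Gross–Zagier and Kolyvagin theorem for odd p, as announced by OpenAI*, arXiv:2612.09147.

[Ca] A. Caraiani, *Monodromy and local-global compatibility for l = p*, Algebra Number Theory 8 (2014).

[Co] C. Cornut, *An Euler system of Heegner type*, preprint (2018).

[De] P. Deligne, *Variétés de Shimura*, Proc. Sympos. Pure Math. 33, part 2 (1979).

[DHKZ] P. Daniels, P. van Hoften, D. Kim, M. Zhang, *Igusa stacks and the cohomology of Shimura varieties II*, arXiv:2603.24921.

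[Di] D. Disegni, *Theta cycles and the Beilinson–Bloch–Kato conjectures*, arXiv:2303.17817.

[EG] M. Emerton, T. Gee, *p-adic Hodge-theoretic properties of étale cohomology with mod p coefficients, and the cohomology of Shimura varieties*, Algebra Number Theory 9 (2015).

[FPR] J.-M. Fontaine, B. Perrin-Riou, *Autour des conjectures de Bloch et Kato*, Proc. Sympos. Pure Math. 55, part 1 (1994).

[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[Is] H. Ishimoto, *The endoscopic classification of representations of non-quasi-split odd special orthogonal groups*, arXiv:2301.12143.

[Ko] V. Kolyvagin, *Euler systems*, The Grothendieck Festschrift II (1990).

[Kos] T. Koshikawa, *Eichler–Shimura relations for local Shimura varieties*, arXiv:2106.10603.

[KP] C. Khare, S. Patrikis, *Effective bounds for adjoint Bloch–Kato Selmer groups of Hilbert modular forms*, arXiv:2611.33361.

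[Li] T. Liu, *Torsion p-adic Galois representations and a conjecture of Fontaine*, Ann. Sci. ÉNS 40 (2007).

[Liu] Y. Liu, *Hirzebruch–Zagier cycles and twisted triple product Selmer groups*, Invent. Math. 205 (2016).

[Lo] D. Loeffler, *Images of adelic Galois representations for modular forms*, Glasgow Math. J. 59 (2017).

[LS] S. Lai, C. Skinner, *Anti-cyclotomic Euler system of diagonal cycles*, arXiv:2408.01219.

[LTXZZ] Y. Liu, Y. Tian, L. Xiao, W. Zhang, X. Zhu, *On the Beilinson–Bloch–Kato conjecture for Rankin–Selberg motives*, Invent. Math. 228 (2022).

[MP] K. Madapusi Pera, *Toroidal compactifications of integral models of Shimura varieties of Hodge type*, Ann. Sci. ÉNS 52 (2019).

[Ne] J. Nekovář, *The Euler system method for CM points on Shimura curves*, LMS Lecture Notes 320 (2007).

[NN] J. Nekovář, W. Nizioł, *Syntomic cohomology and p-adic regulators for varieties over p-adic fields*, Algebra Number Theory 10 (2016).

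[NT] J. Newton, J. Thorne, *Adjoint Selmer groups of automorphic Galois representations of unitary type*, J. Eur. Math. Soc. 25 (2023).

[St] E. Studnia, *On obstructions to the Euler system method for Rankin–Selberg convolutions*, arXiv preprint (2024).

[Sw] N. Sweeting, *On the Bloch–Kato conjecture for some four-dimensional symplectic Galois representations*, arXiv:2503.19226.

[Ve] A. Venkatesh, *Derived Hecke algebra and cohomology of arithmetic groups*, Forum Math. Pi 7 (2019).

[Vi] M.-F. Vignéras, *The pro-p-Iwahori Hecke algebra of a reductive p-adic group I*, Compos. Math. 152 (2016).

[Xu] R. Xu, *Higher-rank Euler system arguments without big-image hypotheses*, arXiv:2612.43967.
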